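\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Link}{\mathcal{L}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\begin{abstract}
Random sums of spherical harmonics with degrees between $\alpha n$ and $n$ are described, at the wavelength scale, by a planar Gaussian field whose spectrum is an annulus. The percolation model of Bogomolny and Schmit predicts that the nodal lines of such a field are closed. The known proofs of statements of this kind require a nonnegative covariance, which an annular spectrum rules out.

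We prove that all nodal lines and nodal domains are bounded for every Gaussian field obtained by convolving white noise with a smooth radial kernel of stretched exponential decay. This includes arbitrarily narrow spectral windows. We also show that the density of nodal lines of diameter at least $R$ is $R^{-2}$, up to a factor smaller than any iterated logarithm. It follows that narrow-band random waves on a closed surface have no giant nodal domain.
\end{abstract}

\title[Nodal lines of narrow-band random waves]{Boundedness of the nodal lines of narrow-band random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The zero set of a Laplace eigenfunction on a surface is a system of curves, and the simplest thing to measure about it is its total length. For a random spherical harmonic of degree $n$ this quantity is well understood. Its mean is of order $n$ \cite{Berard}, Wigman \cite{W} showed that its variance is only of order $\log n$, and it obeys a central limit theorem \cite{MRW}.

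None of this tells us how the length is shared among the individual curves. It might be carried by small loops, or a positive proportion of it might lie on one curve that wanders over the whole surface. The percolation model of Bogomolny and Schmit \cite{BS} predicts the first alternative. We prove this prediction for random waves whose frequencies lie in a window of arbitrarily small fixed relative width.

\subsection{Band-limited waves}

Let $\M$ be a closed smooth Riemannian surface, and let $\varphi_j$ be an orthonormal basis of real eigenfunctions, $\Delta\varphi_j+\lambda_j^2\varphi_j=0$. For $0<\alpha<1$ define the window
\begin{equation}\label{eq:window}
\chi(t)=\exp\left(-\frac{1}{(t-\alpha)(1-t)}\right),\qquad \alpha<t<1,
\end{equation}
with $\chi=0$ elsewhere. The corresponding band-limited wave is
\begin{equation}\label{eq:F}
F_\lambda=\sum_j \chi(\lambda_j/\lambda)\,a_j\varphi_j,
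\end{equation}
where the $a_j$ are independent standard Gaussians. On the round sphere, $F_\lambda$ is a weighted sum of independent random spherical harmonics of degrees between about $\alpha\lambda$ and $\lambda$.

By the local Weyl law \cite{H,NS2}, the covariance of $y\mapsto F_\lambda(\exp_x(y/\lambda))$, suitably normalized, converges locally in $C^\infty$ as $\lambda\to\infty$, uniformly in $x\in\M$. The limit is the covariance of the planar field with spectral density $\chi(|\xi|)^2$. Letting $\alpha\to1$ then gives Berry's Random Wave Model (RWM), with covariance $J_0(|x-y|)$.

\subsection{Random model}

We work with the planar fields
\[
f=q*W,
\]
where $W$ is white noise on $\R^2$ and $q\not\equiv0$ is a smooth real radial function. Our only assumption is that, for some $a\in(0,1]$ and every multi-index $\beta$,
\begin{equation}\label{eq:decay}
|\partial^\beta q(x)|\le C_\beta\, e^{-|x|^a}.
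\end{equation}
Nothing is required of the sign of $q$, the sign of the covariance, or the location of the spectrum.

The window \eqref{eq:window} is of Gevrey class $2$, so the kernel with $\widehat q(\xi)=\chi(|\xi|)$ satisfies \eqref{eq:decay} with $a=1/3$. Any other compactly supported Gevrey window on $(0,\infty)$ would do as well.

\subsection{Some conventions}

We write $B(x,r)$ for a closed disc, and $B(r)=B(0,r)$. A \emph{nodal line} is a component of the zero set, a \emph{nodal arc} is a compact subarc of a nodal line, and a \emph{nodal domain} is a component of the complement of the zero set. A path is \emph{positive} if the field is positive on it. A \emph{circuit} in an annulus is a closed path winding once around it.

The $k$-fold iterated logarithm is denoted by $\log_k$. The letters $C,c$ stand for positive absolute constants, while constants implied by $\ll$ may depend on $q$. The meaning of ``large'' may also depend on $q$.

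\subsection{Nodal percolation and related subjects}

When the covariance is nonnegative, increasing events are positively correlated (the FKG inequality), and this allows paths to be glued together. In that setting Alexander \cite{Al} proved that level lines are bounded, and Beffara and Gayet \cite{BG1} established box-crossing estimates. See \cite{MV,KST} for later developments, and \cite{BMW} for the Kostlan ensemble, whose negative correlations disappear in the limit.

A field with annular spectrum has a covariance of integral zero, so these results do not apply to it. Without FKG, Muirhead, Rivera and Vanneuville \cite{MRV} proved that the level lines at every \emph{nonzero} level are bounded. They call the zero level the most fundamental remaining question in the subject, and conjecture that the nodal lines are bounded too \cite[Section 1.5.1]{MRV}. For lattice models without FKG, box-crossing estimates are known near the product measure \cite{BG2}, and there are non-coexistence theorems in a half-plane \cite{KK}. In the full plane, infinite clusters of both colours can coexist, even under translation invariance and finite energy \cite{HM}.

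Our main result confirms the conjecture for all the fields described above.

\begin{theorem}\label{thm:bounded}
Almost surely, every component of $\{f\ge0\}$ and of $\{f\le0\}$ is bounded. In particular, all nodal domains are bounded and all nodal lines are closed. Moreover, for every $k$ and all $R\ge R_0(q,k)$, the probability that some such component meets both $B(1)$ and $\partial B(R)$ is at most $\exp(-\log R/\log_kR)$.
\end{theorem}

By \cite[Theorem 1.3]{MRV}, the set $\{f\ge-\ell\}$ has an unbounded component when $\ell>0$. Theorem \ref{thm:bounded} therefore completes the Harris--Kesten theorem for these fields. We deduce it from the following crossing estimate.

\begin{theorem}\label{thm:circuit}
For every $k$, every $\varepsilon\in(0,1)$ and all $R\ge R_0(q,k,\varepsilon)$, the annulus $R\le|x|\le(1+\varepsilon)R$ contains a positive circuit with probability at least $1/\log_kR$.
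\end{theorem}

Since $\varepsilon$ is arbitrary, the same bound holds for crossing a rectangle of any fixed shape in the long direction.

Mark each nodal line at its lexicographically smallest point, and let $\mathcal D(R)$ be the expected number, per unit area, of marks of nodal lines of diameter at least $R$. For the interfaces of critical percolation this density is of order $R^{-2}$.

\begin{theorem}\label{thm:density}
For every $k$ and all $R\ge R_0(q,k)$,
\[
\frac{1}{R^2\log_kR}\le\mathcal D(R)\le\frac{\log_kR}{R^2}.
\]
\end{theorem}

\subsection{Distribution of the nodal length on a surface}

Let $\mathcal Z_R(F_\lambda)$ be the total length of the nodal lines of \eqref{eq:F} of diameter greater than $R/\lambda$. Let $\mathcal V_R(F_\lambda)$ be the total area of the nodal domains of diameter greater than $R/\lambda$. The expected length of the whole nodal set is of order $\lambda$.

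\begin{corollary}\label{cor:surface}
For every closed surface $\M$ and every $\alpha\in(0,1)$,
\[
\lim_{R\to\infty}\limsup_{\lambda\to\infty}
\left(\frac{\E[\mathcal Z_R(F_\lambda)]}{\lambda}+\E[\mathcal V_R(F_\lambda)]\right)=0 .
\]
In particular, the area of the largest nodal domain of $F_\lambda$ tends to zero in probability.
\end{corollary}

\subsection{Discussion}

\subsubsection{Narrow bands vs.\ RWM}

By a diagonal argument, the last assertion of Corollary \ref{cor:surface} persists when $\alpha=\alpha(\lambda)$ tends to $1$ slowly enough. These ensembles are monochromatic, in the sense that their local limit is the RWM. We do not prove that the nodal lines of the RWM itself are bounded, and our results do not cover a single eigenspace or a window with a sharp cutoff. In those cases the covariance decays too slowly for our method.

\subsubsection{The iterated logarithms}

We expect Theorems \ref{thm:circuit} and \ref{thm:density} to hold with constants in place of $\log_kR$, but we do not prove this. The only loss occurs in Proposition \ref{prop:arcs} below.

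\subsection{On the proof of the main results}

We use neither a correlation inequality nor finite energy, that is, the possibility of prescribing the nodal picture in a small disc at bounded cost. Up to scale $R$, the field may be replaced by one whose range of dependence is a power of $\log R$. The proof then has two parts.

The first part shows that only a few long nodal arcs meet a given disc. As in the arguments of Russo \cite{R} and Seymour--Welsh \cite{SW}, we explore one crossing and aim an independent path at it. We cannot glue the two, but all the nodal lines between them have to pass through one small gap. A count in the spirit of Burton and Keane \cite{BK} then bounds the number of lines in such a gap by the number seen at scale $(\log R)^{O(1)}$. Iterating gives a bound smaller than any $\log_kR$.

The second part produces long positive paths. On a torus, a non-contractible curve of constant sign exists for topological reasons. Because there are few long arcs, such a curve is described by a small amount of combinatorial data, and the box inequality of extremal graph theory lets us reproduce these data in the plane. This yields straight paths. Rotation invariance and the pigeonhole principle allow them to turn by a small angle, and so to close up.

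\subsection{Plan of the paper}

Section \ref{sec:finite} introduces the finite range fields. The two parts of the argument occupy sections \ref{sec:arcs} and \ref{sec:circuits}, and section \ref{sec:proofs} derives the results stated above. Appendix \ref{apx:trunc} treats the truncation of the kernel, and Appendix \ref{apx:comb} proves two standard facts about product measures.

\section{Reduction to finite range}\label{sec:finite}

\subsection{Truncated fields}

Following \cite{MV}, we truncate the kernel. Fix a smooth function $\psi$, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. For a large integer $w$ put
\[
q_w(x)=q(x)\psi(|x|/w),\qquad f_w=q_w*W .
\]
The restriction of $f_w$ to a set is determined by the noise within distance $w$ of that set.

Let $g$ be $f$ or $f_w$. Then $g$ is smooth, and its law is invariant under the isometries of the plane and under $g\mapsto-g$. The vector $(g(x),\nabla g(x))$ is nondegenerate. Hence, by Bulinskaya's lemma \cite{AW}, the zero set is almost surely a smooth one-dimensional manifold that is transversal to any given line or circle and avoids any given point. We use this without further comment.

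In a rhombus, either a positive path joins one pair of opposite sides or a negative path joins the other pair, and not both. Reflecting in a diagonal and changing the sign, we obtain
\begin{equation}\label{eq:half}
\PP(\text{a positive path in a rhombus joins two given opposite sides})=\tfrac12 .
\end{equation}

\subsection{Long nodal arcs}

For $\rho\ge1$ let $N_g(\rho)$ be the largest number of pairwise disjoint nodal arcs of diameter at least $\rho$ that meet $B(\rho)$. Shortening them, we may assume that they have diameter exactly $\rho$ and lie in $B(2\rho)$. We write
\[
\Nb(\rho)=\E[N_f(\rho)],\qquad \Nb_w(\rho)=\E[N_{f_w}(\rho)].
\]
By covering, replacing $B(\rho)$ in this definition by any disc of radius $A\rho$, $A\ge1$, multiplies the expectation by at most $CA^2$.

If $u$ is the covariance of $g$, the two-point correlation function in the Kac--Rice formula \cite{AW} is at most
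\[
\frac{\E|\nabla g(0)|^2}{2\pi\sqrt{u(0)^2-u(x)^2}}\ll\frac1{|x|},\qquad |x|\le2 .
\]
This is uniform in $w$, because the covariances converge in $C^2$. So the nodal length in a unit disc has bounded second moment. As $\rho N_g(\rho)\le\len(g^{-1}(0)\cap B(2\rho))$, it follows that
\begin{equation}\label{eq:trivial}
\E[N_g(\rho)^2]\ll\rho^2 .
\end{equation}
In section \ref{sec:arcs} we prove a much better bound for the mean.

\begin{proposition}\label{prop:arcs}
For every $k$ and all $R\ge R_0(q,k)$, we have $\Nb(\rho)\le\log_kR$ for $1\le\rho\le R$.
\end{proposition}

The next lemma is proved in Appendix \ref{apx:trunc}.

\begin{lemma}\label{lem:trunc}
Let $R$ be large and $w=w(R):=\lceil(\log R)^{2/a}\rceil$. With probability at least $1-R^{-10}$ there is a homeomorphism $\Phi$ of $\R^2$, moving each point by at most $1$, such that $\sgn f_w(\Phi(x))=\sgn f(x)$ for all $x\in B(10R)$.
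\end{lemma}

Such a homeomorphism changes diameters by at most $2$. Using \eqref{eq:trivial} and the Cauchy--Schwarz inequality on the exceptional event, we get, for $w=w(R)$ and $4\le\rho\le R$,
\begin{equation}\label{eq:transfer}
\Nb(\rho)\le C\Nb_w(\rho/2)+1,\qquad \Nb_w(\rho)\le C\Nb(\rho/2)+1 .
\end{equation}

\subsection{Explored sets}

Let $g=f_w$. A compact set $\K=\K(g)$, contained in a fixed disc, is called \emph{explorable} if $\K(\tilde g)=\K(g)$ whenever $\tilde g=g$ on the $1$-neighbourhood of $\K(g)$. A finite union of explorable sets is explorable.

\begin{lemma}\label{lem:fresh}
Let $\K$ be explorable. On an enlarged probability space there is a copy $g'$ of $g$ such that $g'=g$ at all points at distance at least $3w$ from $\K$, and $g'$ is independent of the pair formed by $\K$ and the restriction of $g$ to the $1$-neighbourhood of $\K$.
\end{lemma}

\begin{proof}
Write $g=\sum_Q\xi_Q$, where $Q$ runs over the squares of the unit grid and the $\xi_Q=q_w*(W1_Q)$ are independent. Let $I$ be the set of squares within distance $w+1$ of $\K$. Changing the $\xi_Q$ with $Q\notin I$ does not change $g$ on the $1$-neighbourhood of $\K$, so it changes neither $\K$ nor $I$. Thus the event $\{I=I_0\}$ is determined by $(\xi_Q)_{Q\in I_0}$. Conditionally on $I$ and $(\xi_Q)_{Q\in I}$, the other $\xi_Q$ therefore keep their original joint law. Define $g'$ by replacing the $\xi_Q$, $Q\in I$, with independent copies.
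\end{proof}

\section{The number of long nodal arcs}\label{sec:arcs}

Throughout this section $w$ is large, $g=f_w$, and
\[
s=10w,\qquad r=s^4,\qquad M=1+\sup_{s\le\rho\le s^5}\Nb_w(\rho).
\]

\begin{proposition}\label{prop:scales}
We have $\Nb_w(\rho)\le CM$ for $s\le\rho\le e^w$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:arcs} assuming Proposition \ref{prop:scales}]
Let $M^*(R)=1+\sup_{1\le\rho\le R}\Nb(\rho)$, and take $w=w(R)$, so that $R\le e^w$. Combining Proposition \ref{prop:scales} with both inequalities in \eqref{eq:transfer} gives, for large $R$,
\[
M^*(R)\le CM^*(s^5)\le CM^*\big((\log R)^{11/a}\big).
\]
Iterate this $k+1$ times, and then use the bound $M^*(R)\ll R$ from \eqref{eq:trivial}. The result is $M^*(R)\ll_k(\log_{k+1}R)^{11/a}=o(\log_kR)$.
\end{proof}

\subsection{Gates and chords}

A \emph{gate} with margin $\eta$ is a parallelogram $\Pi=\Sigma\cap\Sigma^+$, where $\Sigma$ and $\Sigma^+$ are nonparallel closed strips of widths $\ell$ and $\ell+2\eta$. The sides on $\partial\Sigma^+$ are its \emph{ends}, and the other two sides are its \emph{top} and \emph{bottom}. The points of $\Pi$ at distance at least $\eta$ from $\partial\Sigma^+$ form a rhombus. An arc \emph{passes} the gate if it has a subarc in $\Pi$ that joins the ends and avoids the top and bottom.

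\begin{lemma}\label{lem:gates}
For every integer $n\ge1$ there is a finite family of gates, with a common margin $\eta\in(0,1)$, with the following property. Every arc of diameter $1$ in $B(2)$ either passes one of these gates or contains $n$ disjoint subarcs of diameter at least $1/6$.
\end{lemma}

Now let $D=B(2\rho)$. A \emph{chord} is a component of $g^{-1}(0)\cap D$ that meets $\partial D$; it is an arc with both ends on $\partial D$. An \emph{arm} of a disc $b\subset D$ is a subarc of a chord that runs from $\partial D$ to its first visit to $b$. Each chord meeting $b$ carries two arms of $b$. Let $Z$ be the number of arms of $B(3\rho/2)$, and put
\[
\kappa=\max_{x\in\Z^2\cap B(\rho)}\#\{\text{chords meeting }B(x,s)\}.
\]

\begin{lemma}[Key Lemma]\label{lem:key}
If $4r\le\rho\le e^w$, then $\E[\kappa]\le CM+\E[\sqrt Z]$.
\end{lemma}

These lemmas are proved in sections \ref{sec:key} and \ref{sec:aux}.

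\subsection{Proof of Proposition \ref{prop:scales}}

Let $U=1+\sup_{s\le\rho\le e^w}\Nb_w(\rho)$, which is finite by \eqref{eq:trivial}, and let $s^5\le\rho\le e^w$. Dilate the gates of Lemma \ref{lem:gates} by $\rho$. A \emph{crossing} of a gate $\Pi$ is a component of $g^{-1}(0)\cap\Pi$ that joins the ends. Let $X_\Pi$ be the number of crossings. Disjoint nodal arcs that pass $\Pi$ contain distinct crossings, so
\[
\Nb_w(\rho)\le\sum_\Pi\E[X_\Pi]+\frac Cn\,\Nb_w(\rho/6).
\]
Fix an absolute constant $n$ for which the last term is at most $U/2$. The undilated gates and their margin $\eta$ are then fixed as well.

Consider one gate. Call a crossing \emph{exposed} if it comes within $3w$ of a point of the rhombus that either lies on the top side or is joined to the top side by a positive path in the rhombus.

Number the zeros of $g$ on one end of the gate. Let $\K_j$ be the union of this end and the component of $g^{-1}(0)\cap\Pi$ that starts at the $j$-th zero, if there is one. This set is explorable. Suppose that the component is a crossing. By \eqref{eq:half}, with conditional probability $1/2$ the copy $g'$ of Lemma \ref{lem:fresh} has a positive path from the top to the bottom of the rhombus. This path meets the crossing, and it stays at distance at least $\eta\rho>3w$ from the ends. Hence $g'=g$ along it until it comes within $3w$ of the crossing, which is therefore exposed. Summing over $j$,
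\[
\E[X_\Pi]\le2\,\E[\#\{\text{exposed crossings}\}].
\]

Let $\gamma$ be the lowest exposed crossing, and let $x$ be a point showing that it is exposed. A crossing above $\gamma$ divides $\Sigma^+$ into two parts, with the top side and $x$ in one part and $\gamma$ in the other. So it meets the segment from $x$ to the nearest point of $\gamma$. Consequently \emph{all} exposed crossings meet $B(x,3w)$.

Put $\rho'=\eta\rho/4$, so that $4r\le\rho'\le e^w$. Cover the $1$-neighbourhood of the rhombus by at most $C$ discs $B(y,\rho')$, with $y\in\Z^2$ within distance $1$ of the rhombus. The doubled discs lie in the interior of $\Sigma^+$. For one of them, the exposed crossings contain distinct chords that all meet the same disc $B(x',s)$, with $x'\in\Z^2\cap B(y,\rho')$. We apply Lemma \ref{lem:key} to each doubled disc. Since $\E[Z]\le C\Nb_w(\rho'/2)\le CU$, this gives
\[
\E[X_\Pi]\le C(M+\sqrt U).
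\]
Taking the supremum over $\rho$, we find $U\le C(M+\sqrt U)+U/2$. Hence $U\le CM$. \qed

\subsection{Proof of the Key Lemma}\label{sec:key}

We need one more lemma, proved in section \ref{sec:aux}. It joins three given points, at a polynomial cost in probability, with a bounded number of short gaps.

\begin{lemma}\label{lem:tripod}
Let $t\ge100w$ and $y_1,y_2,y_3\in\partial B(t)$. With probability at least $ct^{-12}$, these points lie in a connected subset of $B(t)$ made of positive paths and at most nine segments of length at most $4w$.
\end{lemma}

\emph{Step 1: many arcs at small scales.}
Let $\A_k(y)$ be the event that $k$ disjoint nodal arcs cross the annulus $s\le|z-y|\le s^2$. This annulus contains the annuli $4^js\le|z-y|\le2\cdot4^js$ for $0\le j<J$, where $J$ is the least integer with $8^J\ge s$. The restrictions of $g$ to them are independent. By Markov's inequality, each is crossed by $k$ disjoint nodal arcs with probability at most $M/k$. With $K=\lceil2^{300}M\rceil$ we obtain
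\begin{equation}\label{eq:Ak}
\PP(\A_k(y))\le(M/k)^J\le s^{-100}(K/k)^{10},\qquad k\ge K.
\end{equation}
Note also that $K\le s^6$, by \eqref{eq:trivial}.

\emph{Step 2: junctions are few.}
Let $\mathcal T=\{r+3js^2:0\le j<s\}$, so that $t+w\le2r$ for $t\in\mathcal T$. Call $x\in\Z^2\cap B(\rho)$ a \emph{junction} if, for some $t\in\mathcal T$, the disc $b=B(x,t+w)$ has three arms $\gamma_1,\gamma_2,\gamma_3$ with the following properties.
\begin{enumerate}
\item Their starting points $e_1,e_2,e_3$ cut $\partial D$ into three arcs, each of which contains the starting points of at least $25K$ other arms of $b$.
\item Their end points lie in a connected set $T\subset b$ that meets at most $12K$ chords.
\end{enumerate}
We claim that
\begin{equation}\label{eq:junctions}
\#\{\text{junctions}\}\le Cr^2Z^3 .
\end{equation}
Since $b\subset B(3\rho/2)$, there are at most $Z^3$ possible triples $(e_1,e_2,e_3)$. It suffices to show that two junctions with the same triple have intersecting discs $b,b'$.

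Suppose that $b\cap b'=\emptyset$, and let $i\ne j$. Two arms of $b'$ that start on different arcs of $\partial D\setminus\{e_i,e_j\}$, together with $b'$, separate $e_i$ from $e_j$. A connected subset of $D\setminus b'$ containing $e_i$ and $e_j$ therefore meets all the arms of $b'$ that start on one of these two arcs. By (1), it meets more than $12K$ chords. But the connected set $\gamma_i\cup T\cup\gamma_j$ belonging to $b$ meets at most $12K$ chords. So it meets $b'$, which means that $\gamma_i$ or $\gamma_j$ does.

This holds for every pair $i\ne j$. Hence for at least two indices $i$, the chord starting at $e_i$ visits $b'$ before $b$. By symmetry, for at least two indices it visits $b$ before $b'$. This contradiction proves \eqref{eq:junctions}.

\emph{Step 3: choosing a circle.}
Fix $x\in\Z^2\cap B(\rho)$. For $t\in\mathcal T$ let $\mathcal G_t$ be the $\sigma$-field of the noise outside $B(x,t)$, and let $\mathcal B_t$ be the union of the events $\A_K(y)$ over $y\in\Z^2\cap B(x,t+s)$. By \eqref{eq:Ak}, $\PP(\mathcal B_t)\le Cs^{-92}$. Call $t$ \emph{clean} if
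\[
\PP(\mathcal B_t\mid\mathcal G_t)\le s^{-49}.
\]
By Markov's inequality this fails with probability at most $1/e$. Whether $t$ is clean depends only on the noise in the annulus $t<|z-x|<t+3s^2$, and these annuli are disjoint. Therefore
\begin{equation}\label{eq:clean}
\PP(\text{no }t\in\mathcal T\text{ is clean})\le e^{-s}.
\end{equation}

\emph{Step 4: many arms produce a junction.}
The arms of $b=B(x,t+w)$ and the number $Z$ are $\mathcal G_t$-measurable. Condition on $\mathcal G_t$, and suppose that $t$ is clean and that $b$ has at least $100K$ arms. Choose three of them satisfying (1).

The field in $B(x,t-w)$ is independent of $\mathcal G_t$. Apply Lemma \ref{lem:tripod} to the radial projections of the three end points onto $\partial B(x,t-w)$, and add the three radial segments. With conditional probability at least $c(2r)^{-12}\ge2s^{-49}$, the end points then lie in a connected set $T\subset b$ made of positive paths and at most twelve segments of length at most $4w$.

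Positive paths meet no chords. Each segment lies in a disc $B(y,s)$ with $y\in\Z^2\cap B(x,t+s)$, so it meets fewer than $K$ chords unless $\mathcal B_t$ occurs. As $t$ is clean, $x$ is a junction with conditional probability at least $s^{-49}$.

If $B(x,r)$ has at least $100K$ arms, then so does each $B(x,t+w)$. Summing over the $s$ values of $t$ and using \eqref{eq:clean}, we get for every $k$
\begin{multline}\label{eq:outer}
\PP\big(B(x,r)\text{ has at least }100K\text{ arms},\ Z\le k^2\big)\\
\le e^{-s}+s^{50}\,\PP\big(x\text{ is a junction},\ Z\le k^2\big).
\end{multline}

\emph{Step 5: conclusion.}
Let $k\ge100K$. If $k$ chords meet $B(x,s)$ and $Z\le k^2$, then both $\A_k(x)$ and the event on the left of \eqref{eq:outer} occur. These two events are independent, because $s^2+2w<r$. Sum over $x$, and use \eqref{eq:Ak}, \eqref{eq:junctions} and the bounds $\rho^2e^{-s}\le1$, $K\le s^6$. This gives
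\[
\PP(\kappa\ge k,\ Z\le k^2)\le s^{-100}(K/k)^{10}\cdot Cs^{58}k^6\le(K/k)^4 .
\]
Hence
\[
\E[\kappa]\le100K+\sum_{k\ge100K}(K/k)^4+\sum_{k\ge1}\PP(Z>k^2)\le101K+\E[\sqrt Z].
\]
This proves Lemma \ref{lem:key}. \qed

\subsection{Proofs of auxiliary lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:gates}]
Put $\eta=1/(16n)$ and $d_j=1/2+4j\eta$ for $0\le j\le2n$. Let $\gamma_j$ be the shortest initial subarc of diameter $d_j$.

Suppose first that, for some $j\ge1$, the arc $\gamma_j$ has width at most $d_{j-1}$ in some direction. It then lies in a strip of width $d_{j-1}+\eta$, at distance at least $\eta/2$ from the boundary. In the direction of its diameter, it overshoots a strip of width $d_{j-1}+3\eta$ by $\eta/2$ on each side. These clearances allow us to take both strips from a finite collection depending only on $n$. The strips are not parallel, since $\gamma_j$ lies in the narrower one and crosses the wider one. They form a gate that the arc passes.

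Otherwise, for every $j\ge1$, all the widths of $\gamma_j$ exceed the diameter of $\gamma_{j-1}$. So $\gamma_j\setminus\gamma_{j-1}$ meets at least one of any two parallel supporting lines of $\gamma_j$. Let $p$ be the last point of $\gamma_j$ and $z$ the centroid of its convex hull. Take the supporting lines parallel to a line through $p$ and $z$. The centroid of a planar convex body is at least a third of the width away from each supporting line, so both lines are at distance at least $1/6$ from $p$. Thus the closure of $\gamma_j\setminus\gamma_{j-1}$ has diameter at least $1/6$. The odd values of $j$ give $n$ disjoint subarcs.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tripod}]
We first show that for every $y\in\partial B(t)$,
\begin{equation}\label{eq:point}
\PP\big(\text{a positive path in }B(t)\text{ joins }B(y,w)\text{ to }B(1)\big)\ge ct^{-4}.
\end{equation}
Let $d=t-w/2$. By \eqref{eq:half}, with probability $1/2$ a positive path crosses a given square of side $d$. A minimal subpath of diameter at least $d$ has end points $v,v'$ at distance $d$, and lies in $B(v,d)$. There are at most $Ct^4$ possibilities for the integer points nearest to $v$ and $v'$, so some pair occurs with probability at least $ct^{-4}$. Apply an isometry that sends the first point of this pair to $0$ and the second onto the ray through $y$. This proves \eqref{eq:point}.

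Let $\K_0=\{0\}$. For $i=1,2,3$ let $\K_i$ be the closure of the union of $B(y_i,w)\cap B(t)$ with the components of $\{g>0\}\cap B(t)$ that meet it. These sets are explorable. Let $E_i$ be the event that $\K_i$ comes within $3w$ of $\K_0\cup\dots\cup\K_{i-1}$. Apply Lemma \ref{lem:fresh} to this union. If $g'$ has a path as in \eqref{eq:point} with $y=y_i$, then following it until it comes within $3w$ of the union shows that $E_i$ occurs. Hence $\PP(E_1\cap E_2\cap E_3)\ge(ct^{-4})^3$.

On $E_i$, the point $y_i$ is joined to $0$ or to an earlier $y_j$ by positive paths and at most three segments of length at most $4w$: one at $y_i$, one across the gap, and one at $y_j$. The union of these three connections is the required set.
\end{proof}

\section{Construction of circuits}\label{sec:circuits}

In this section we turn a bound for $\Nb_w$ into a lower bound for the probability of a circuit. The dependence is very poor, but it is uniform in $w$, and Proposition \ref{prop:arcs} can absorb it.

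\begin{proposition}\label{prop:circuit}
Let $\varepsilon\in(0,1)$, let $m\ge m_0(\varepsilon)$ be an integer, and put $\Xi=\exp\exp(m^{300})$. Suppose that $L:=R/\Xi\ge w$ and $\Nb_w(L)\le m/500$. Then $f_w$ has a positive circuit in the annulus $R\le|x|\le(1+\varepsilon)R$ with probability at least $\exp(-\Xi^2)$.
\end{proposition}

Let $g=f_w$. A \emph{port} at $x$ is a component of $\{g>0\}\cap B(x,2L)$ that meets both $B(x,L)$ and $\partial B(x,2L)$. If there are $j\ge2$ ports, choose in each a path across the annulus between these two circles. Between any two consecutive paths there is a nodal arc across the annulus, which gives $j$ disjoint arcs. Hence
\begin{equation}\label{eq:ports}
\PP(\text{there are more than }m\text{ ports at }x)\le1/500 .
\end{equation}
We number the ports at $x$ by a fixed measurable rule applied to the restriction of $g(x+\cdot)$ to $B(2L)$.

\subsection{A cycle on the torus}\label{sec:torus}

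Define a graph whose vertices are the pairs $(v,i)$ such that $v\in L\Z^2$, $i\ge1$, and the number of ports at $v$ is between $i$ and $m$. Join $(v,i)$ to $(v',i')$ if $|v-v'|\le2L$ and the corresponding ports intersect. Since $w\le L$, the presence of a given edge is determined by the noise in an $8\times8$ block of squares of the grid $L\Z^2$.

Now use white noise on the torus $\R^2/10L\Z^2$ in place of $W$. This gives a periodic field, whose law on each disc of radius $2L$ is that of $g$. It always has a non-contractible closed curve of constant sign. Indeed, if some nodal line is non-contractible, we push it slightly to one side. If none is, the nodal lines bound discs, and the complement of these discs contains such a curve. By symmetry and \eqref{eq:ports}, with probability at least $1/2-100/500>1/4$ there is a positive non-contractible curve and no point of $L\Z^2$ has more than $m$ ports.

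Lift this curve to an unbounded periodic path in the plane. To each of its points assign a nearest $v\in L\Z^2$ and the port at $v$ containing that point. Following the path in small steps, we obtain a walk in the graph from some vertex to a translate of it by a nonzero element of $10L\Z^2$. There are at most $100m$ vertices modulo $10L\Z^2$, so a shortest walk of this kind has at most $100m$ steps.

Modulo $10L\Z^2$, the number of possible such walks is at most $(Cm)^{101m}\le\frac14e^{m^2}$. So one fixed walk is present with probability at least $e^{-m^2}$. After a translation, it goes from $(0,i_0)$ to $(\tau,i_0)$, where
\[
\tau\in10L\Z^2,\qquad 10L\le|\tau|\le200mL .
\]
Let $E$ be the event that this walk is present. We regard $E$ as a subset of the product of the $100$ probability spaces that describe the noise on the squares of the torus.

\subsection{Unfolding the cycle}

Put
\[
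\Lambda=10^4m\tau,\qquad h=300mL,\qquad \delta=\exp(-m^{253}),
\]
so that $|\Lambda|\ge300h$. The \emph{station} at $x$ is the restriction of the noise to $B(x,10h)$, translated to the origin. Let $\mu$ be its law. The station determines the ports at $x$. If their number is between $i_0$ and $m$, we call port number $i_0$ the \emph{marked port}.

Let $\Link(x,y)$ be the event that the marked ports at $x$ and $y$ exist and are joined by a positive path within distance $h$ of the segment $[x,y]$. It is determined by the noise within distance $2h$ of this segment.

\begin{lemma}\label{lem:link}
There is a set $S$ of stations, each having a marked port, with $\mu(S)\ge\delta/3$ and the following property. Conditionally on any two stations from $S$ at $0$ and $4\Lambda$, the event $\Link(0,4\Lambda)$ has probability at least $\delta^{10}$.
\end{lemma}

\begin{proof}
Take white noise on the cylinder $\R^2/2\Lambda\Z$, which covers the torus. Repeating the walk of section \ref{sec:torus} $2\cdot10^4m$ times gives a closed walk around the cylinder. Its presence is determined by the noise on $t\le Cm^2\le m^{5/2}$ squares.

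Sort these squares into $100$ classes according to their images on the torus, and add independent copies so that each class contains $t$ independent noises. By Lemma \ref{lem:box}, with probability at least
\[
\exp(-m^2t^{100})\ge2\delta,
\]
\emph{every} choice of one noise from each class belongs to $E$. The squares of an $8\times8$ block lie in distinct classes. On this event, therefore, the noise that determines any one edge of the closed walk agrees with part of an element of $E$, and that edge is present.

Let $\Theta(X,Y)$ be the conditional probability, in the plane, of $\Link(0,\Lambda)$ given the stations $X$ at $0$ and $Y$ at $\Lambda$. On the cylinder, the two halves of the closed walk are conditionally independent given these two stations, and each half gives a link. Hence
\[
\iint\Theta(X,Y)\,\Theta(Y,X)\,d\mu(X)\,d\mu(Y)\ge2\delta .
\]
It follows that the set $G$ of pairs with $\Theta(X,Y)\ge\delta$ and $\Theta(Y,X)\ge\delta$ has measure at least $\delta$.

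Let $S$ be the set that Lemma \ref{lem:paths} provides for $G$. Back in the plane, condition on stations $X,X'\in S$ at $0$ and $4\Lambda$. With probability at least $\delta^5/1200$, the stations at $\Lambda,2\Lambda,3\Lambda$ are such that all four consecutive pairs belong to $G$. Given the five stations, the four events $\Link(j\Lambda,(j+1)\Lambda)$ are independent, and together they imply $\Link(0,4\Lambda)$. The conditional probability of the latter is thus at least $\delta^9/1200\ge\delta^{10}$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:circuit}}

Consider the pairs $(X,P)$, where $X$ is a station with at most $m$ ports and $P$ is one of its ports. Give them the measure $\nu$ obtained from $\mu$ and counting measure. This measure is invariant under rotations and has total mass at most $m$. Let $S_0$ be the set of pairs in which $X\in S$ and $P$ is the marked port, and let $S_\theta$ be its image under rotation by $\theta$. Each $S_\theta$ has measure $\sigma=\mu(S)\ge\delta/3$.

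Let $J=\lceil6m/\delta\rceil$ and $\theta_j=2\pi j/(m\cdot J!)$ for $1\le j\le J$. By the Cauchy--Schwarz inequality,
\[
\sum_{i\ne j}\nu(S_{\theta_i}\cap S_{\theta_j})\ge\frac{(J\sigma)^2}{m}-J\sigma\ge\frac{(J\sigma)^2}{2m}.
\]
Some term is therefore at least $\sigma^2/(2m)\ge\delta^3$. Since $|i-j|$ divides $J!$, there is an integer $n$ with $m\le n\le m\cdot J!$ such that
\begin{equation}\label{eq:turn}
\nu(S_\theta\cap S_{\theta+2\pi/n})\ge\delta^3\qquad\text{for all }\theta .
\end{equation}

A regular $n$-gon of side $4|\Lambda|$ has circumradius $r_0$ with
\[
h\le r_0\le n|\Lambda|\le Cm^3J!\,L\le\varepsilon R/10,
\]
by the choice of $\Xi$. Dilate it by an integer, so that its circumradius lies between $(1+\frac25\varepsilon)R$ and $(1+\frac12\varepsilon)R$, and centre it at the origin. As $n\ge m_0(\varepsilon)$, its $h$-neighbourhood lies in the given annulus. Orient it anticlockwise and divide it into segments of length $4|\Lambda|$. There are at most $\Xi$ of them, and each is a translate of $[0,4\Lambda]$ rotated by some angle.

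At a division point between segments with angles $\theta$ and $\theta'$, require that the station $X$ have a port $P$ with $(X,P)\in S_\theta\cap S_{\theta'}$. Here $\theta'-\theta$ is $0$ or $2\pi/n$, and at most one port can qualify. By \eqref{eq:turn}, the requirement holds with probability at least $\delta^3$. The stations occupy disjoint discs, so they are independent.

Condition on all the stations, and suppose that they meet these requirements. By Lemma \ref{lem:link} and rotation invariance, the chosen ports at the two ends of a segment are joined by a positive path within distance $h$ of the segment with probability at least $\delta^{10}$. These events are conditionally independent, since the $2h$-neighbourhoods of different segments overlap only inside the discs of the stations. If all of them occur, the paths and ports contain a positive circuit. The probability of this is at least $\delta^{13\Xi}\ge\exp(-\Xi^2)$. \qed

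\section{Proofs of the main results}\label{sec:proofs}

In this section $w=w(R)$ is as in Lemma \ref{lem:trunc}. Since $k$ is arbitrary, constant factors and fixed powers of $\log_{k+1}R$ can be absorbed into $\log_kR$.

\begin{proof}[Proof of Theorem \ref{thm:circuit}]
Take $m=\lceil\log_{k+5}R\rceil$, so that $\exp(\Xi^2)\le\log_{k+1}R$ for large $R$. We apply Proposition \ref{prop:circuit} with $R+1$ and $\varepsilon/2$ in place of $R$ and $\varepsilon$. Clearly $L\ge w$. By \eqref{eq:transfer} and Proposition \ref{prop:arcs}, $\Nb_w(L)\le C\log_{k+6}R\le m/500$. On the event of Lemma \ref{lem:trunc}, the map $\Phi^{-1}$ takes the resulting circuit of $f_w$ to a positive circuit of $f$ in the required annulus. The probability is at least $1/\log_{k+1}R-R^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Consider the annuli $4^j-1\le|x|\le2\cdot4^j+1$ with $\sqrt R\le4^j\le R/4$. There are at least $c\log R$ of them, and the restrictions of $f_w$ to them are independent. By Theorem \ref{thm:circuit} and Lemma \ref{lem:trunc}, each contains a positive circuit of $f_w$ with probability at least $1/(2\log_{k+1}R)$. The same holds for negative circuits.

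Let $\mathcal O_R$ be the event that $f$ has both a positive and a negative circuit in the annulus $1<|x|<R$. Using Lemma \ref{lem:trunc} once more,
\begin{equation}\label{eq:OR}
1-\PP(\mathcal O_R)\le2\exp\left(-\frac{c\log R}{\log_{k+1}R}\right)+R^{-10}\le\exp\left(-\frac{\log R}{\log_kR}\right).
\end{equation}
On $\mathcal O_R$, no component of $\{f\ge0\}$ or $\{f\le0\}$ meets both $B(1)$ and $\partial B(R)$. Let $R\to\infty$, and cover the plane by countably many unit discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
At most $N_f(R)$ nodal lines of diameter at least $R$ have their mark in $B(R)$. Hence $\pi R^2\mathcal D(R)\le\Nb(R)$, and the upper bound follows from Proposition \ref{prop:arcs}.

For the lower bound, consider the annuli $R-1\le|x|\le2R+1$ and $3R-1\le|x|\le4R+1$. By Theorem \ref{thm:circuit}, Lemma \ref{lem:trunc} and independence, $f_w$ has a positive circuit in the first and a negative circuit in the second with probability at least $c(\log_{k+1}R)^{-2}$. On the event of Lemma \ref{lem:trunc}, the field $f$ then has a nodal line in $B(5R)$ that surrounds $B(R-2)$. Thus $25\pi R^2\mathcal D(R)\ge c(\log_{k+1}R)^{-2}-R^{-10}$.
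\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
Let $f$ be the field with $\widehat q(\xi)=\chi(|\xi|)$. The covariances of the normalized fields $F_\lambda(\exp_x(\cdot/\lambda))$ converge to that of $f$. So these fields converge to $f$ in law, locally uniformly, along any sequence $(\lambda,x)$ with $\lambda\to\infty$. The event $\mathcal O_{R/2}$ is open for locally uniform convergence. Let $p(\lambda,R)$ be the supremum over $x$ of the probability that it fails for the rescaled field at $x$. Then \eqref{eq:OR} gives
\[
\lim_{R\to\infty}\limsup_{\lambda\to\infty}p(\lambda,R)=0 .
\]

When the event holds, every nodal line and nodal domain that meets the geodesic disc of radius $1/\lambda$ about $x$ has diameter at most $R/\lambda$. Integrating over $x$, we get $\E[\mathcal V_R(F_\lambda)]\le|\M|\,p(\lambda,R)$. The Kac--Rice bound that precedes \eqref{eq:trivial} applies to the rescaled fields as well, so the nodal length in this disc has second moment $O(\lambda^{-2})$. The Cauchy--Schwarz inequality and another integration over $x$ give $\E[\mathcal Z_R(F_\lambda)]=O(\lambda\sqrt{p(\lambda,R)})$.

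Finally, the largest nodal domain has area at most $\mathcal V_R(F_\lambda)+O(R^2/\lambda^2)$.
\end{proof}

\appendix

\section{Truncating the kernel}\label{apx:trunc}

We prove Lemma \ref{lem:trunc} by the stability argument of Nazarov and Sodin \cite{NS1,NS2}. Let $B=B(10R+3)$ and $\eta=R^{-20}$. By Gaussian concentration, $\|f\|_{C^2(B)}\le R$ outside an event of probability at most $e^{-R}$.

Suppose that this bound holds and that $|f|+|\nabla f|\le\eta$ at some point of $B(10R+2)$. Then the set $\{x\in B:|f|+|\nabla f|\le C\eta\}$ has area at least $(\eta/R)^2$. Its expected area is $\ll R^2\eta^3$, because $(f(x),\nabla f(x))$ has a bounded density. So this happens with probability $\ll R^4\eta=R^{-16}$.

By Sobolev's inequality and \eqref{eq:decay},
\[
\E\|f-f_w\|_{C^1(B)}\ll R\,\|q-q_w\|_{H^3}\ll R\,e^{-c(\log R)^2}.
\]
Hence, with probability at least $1-R^{-10}$, we have
\[
|f|+|\nabla f|\ge\eta,\qquad |f-f_w|+|\nabla(f-f_w)|\le\eta/10
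\]
throughout $B(10R+2)$.

On this event put $g_t=f+t(f_w-f)$ for $0\le t\le1$, and define on $B(10R+2)$
\[
V_t=-\frac{(f_w-f)\,\nabla g_t}{g_t^2+|\nabla g_t|^2}.
\]
Then $|V_t|\le1$. Multiply $V_t$ by a smooth cutoff with values in $[0,1]$, equal to $1$ on $B(10R+1)$ and supported in $B(10R+2)$. Let $\Phi$ be the time one map of the resulting flow. It moves points by at most $1$. Along a trajectory starting in $B(10R)$,
\[
\frac{d}{dt}\,g_t(x_t)=\frac{(f_w-f)\,g_t}{g_t^2+|\nabla g_t|^2}(x_t)\cdot g_t(x_t),
\]
so the sign of $g_t(x_t)$ is constant. \qed

\section{Two lemmas on product measures}\label{apx:comb}

The first lemma is the inequality behind the theorems of K\H{o}v\'ari--S\'os--Tur\'an and Erd\H{o}s \cite{Er}.

\begin{lemma}\label{lem:box}
Let $E$ be a set of measure $p$ in a product of $d$ probability spaces. Sample $t$ independent points from each factor. Then all $t^d$ resulting $d$-tuples belong to $E$ with probability at least $p^{t^d}$.
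\end{lemma}

\begin{proof}
Let $E\subset\Omega\times\Omega'$ have measure $p$. By Jensen's inequality, the set of $(x_1,\dots,x_t,y)$ with $(x_i,y)\in E$ for all $i$ has measure at least $p^t$. Apply this to each of the $d$ factors in turn.
\end{proof}

The second is the dependent random choice lemma from Gowers's proof of the Balog--Szemer\'edi theorem \cite{G}.

\begin{lemma}\label{lem:paths}
Let $(\Omega,\mu)$ be a probability space, and let $G\subset\Omega\times\Omega$ be a symmetric set of measure at least $\delta>0$. There is a set $S$ with $\mu(S)\ge\delta/3$ such that, for all $X,X'\in S$, the set of triples $(Y,Z,Y')$ with
\[
(X,Y),\ (Y,Z),\ (Z,Y'),\ (Y',X')\in G
\]
has measure at least $\delta^5/1200$.
\end{lemma}

\begin{proof}
Write $G_Y=\{X:(X,Y)\in G\}$. Call a pair $(X,Z)$ \emph{poor} if $\mu(G_X\cap G_Z)<\delta^2/20$, and let $b(Y)$ be the measure of the poor pairs in $G_Y\times G_Y$. Then
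\[
\int\mu(G_Y)^2\,d\mu(Y)\ge\delta^2,\qquad\int b(Y)\,d\mu(Y)\le\delta^2/20 .
\]
So for some $Y_0$ the set $V=G_{Y_0}$ satisfies $\mu(V)^2-10\,b(Y_0)\ge\delta^2/2$. In particular $\mu(V)\ge\delta/\sqrt2$, and at most a tenth of $V\times V$ is poor.

Let $S$ be the set of $X\in V$ that form a poor pair with at most a quarter of $V$. Then $\mu(S)\ge\frac35\mu(V)\ge\delta/3$. For $X,X'\in S$, at least half of the points $Z\in V$ form a poor pair with neither. The required measure is therefore at least $\frac{\delta}{2\sqrt2}(\delta^2/20)^2\ge\delta^5/1200$.
\end{proof}

\end{document}
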